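\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\WP}{\omega_{\mathrm{WP}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{subsection}

\begin{document}

\title[Families over complete K\"ahler bases]{Families of canonically
  polarized varieties over complete K\"ahler bases}
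\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Consider a smooth family $f: X \to Y$ of canonically polarized
varieties of dimension $n \geq 1$, that is, a proper holomorphic
submersion with such fibers onto a connected complex manifold. For
projective $Y$, Kebekus and Kov\'acs \cite{KK08} deduced from the
minimal model conjectures that $\Var(f) < \dim Y$ if $\kappa(Y) =
-\infty$, and that $\Var(f) \leq \kappa(Y)$ otherwise. This is now known
unconditionally, also for quasi-projective bases \cite{Pat12, CP15,
  Taj16}. For more general fibers see \cite{PS17} and the recent
preprints \cite{OAI26}, and for numerical inequalities of Arakelov type
see \cite{KT22, Ara26a, Ara26b}. All these results concern algebraic
bases. The present paper shows that the bound on the variation comes
from a pointwise inequality between metrics, which requires neither
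compactness nor an algebraic structure.

We begin with the forms that will be compared.

\begin{defn}[Weil--Petersson form]
  Give each fiber $X_y$ its K\"ahler--Einstein metric $\omega_y$, with
  $\Ric \omega_y = -\omega_y$, and let $dV_y$ be the associated
  probability measure. For $w \in T_{Y,y}$, let $\mu_w$ be the harmonic
  representative of the Kodaira--Spencer class. The
  \emph{Weil--Petersson form} $\WP$ is the $(1,1)$-form of the Hermitian
  form $w \mapsto \int_{X_y} |\mu_w|^2 \, dV_y$.
\end{defn}

The form $\WP$ is smooth, closed and semipositive \cite{Sch12}. Its
maximal rank is the generic rank of the Kodaira--Spencer map, which is
$\Var(f)$. Its class is $2\pi\lambda$, where
$$
\lambda := \frac{f_*\bigl(K_{X/Y}^{n+1}\bigr)}{(n+1)\,K_{X_y}^n}.
$$

\begin{defn}[Canonical currents]\label{def:currents}
  Assume that $Y$ is projective.
  \begin{enumerate}
  \item Let $A$ be a $\Q$-divisor, ample or zero, such that $K_Y+A$ is
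    big, and let $\alpha \in 2\pi c_1(A)$ be a smooth semipositive form.
    The \emph{twisted K\"ahler--Einstein current} is the weak solution of
    $\Ric \omega = -\omega+\alpha$ constructed in \cite{EGZ09, BEGZ10}.
  \item If $\kappa(Y) \geq 0$, the \emph{canonical current} is the
    pull-back to $Y$ of the generalized K\"ahler--Einstein metric on the
    base of the Iitaka fibration, constructed in \cite{ST12, Tsu08}. It
    is zero if $\kappa(Y)=0$.
  \end{enumerate}
\end{defn}

\begin{rem}
  The two constructions are recalled in Sections~\ref{ssec:big} and
  \ref{ssec:can}. We leave out the divisorial parts of these currents,
  which only makes the statements below stronger.
\end{rem}

Our main result reads as follows.

\begin{thm}\label{thm:main}
  Let $Y$ be a connected complex manifold and $f: X \to Y$ a smooth
  family of canonically polarized varieties of dimension $n$. Set $v :=
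  \Var(f)$. Then the inequality
  $$
  \WP \leq C \cdot \omega, \qquad C := \frac12 \binom{n+v}{n-1},
  $$
  holds in each of the following cases.
  \begin{enumerate}
  \item\label{it:complete} The form $\omega$ is a complete K\"ahler metric
    on $Y$ with $\Ric \omega \geq -\omega$.
  \item\label{it:flow} The manifold $Y$ is compact and $\omega =
    \omega(T)/T$, where $\omega(t)$, $0 \leq t \leq T$, is any solution
    of the K\"ahler--Ricci flow $\partial_t \omega(t) = -\Ric \omega(t)$.
  \item\label{it:big} The manifold $Y$ is projective and $\omega$ is a
    twisted K\"ahler--Einstein current.
  \item\label{it:can} The manifold $Y$ is projective, $\kappa(Y) \geq 0$,
    and $\omega$ is the canonical current.
  \end{enumerate}
\end{thm}

\begin{rem}
  For $n=1$ the Weil--Petersson metric is negatively curved, and
  Case~(\ref{it:complete}) is an instance of the Schwarz lemma of Yau and
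  Royden \cite{Yau78, Roy80}. For $n \geq 2$ its curvature contains a
  positive term. To and Yeung \cite{TY15}, following ideas of Viehweg and
  Zuo \cite{VZ03} and of Schumacher \cite{Sch12}, combined the iterated
  Kodaira--Spencer maps into a Finsler metric of negative holomorphic
  sectional curvature. This gives a bound as in Case~(\ref{it:complete})
  when $\dim Y = 1$. In higher dimension, Royden's lemma does not apply,
  as it needs a K\"ahler target. The new step here is a Bochner inequality
  for the operator norms of the iterated maps on the full tensor powers
  of $T_Y$. It involves only the Ricci curvature of $Y$.
\end{rem}

\begin{rem}
  We have not determined the best constant. Fiber powers of a family of
  curves show that it grows at least linearly in $n$, and we do not know
  whether it can be taken independent of $v$ when $n \geq 2$. An
  application to Stein manifolds is given in Theorem~\ref{thm:stein}.
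\end{rem}

Applying Case~(\ref{it:complete}) to small multiples of a given metric,
we obtain a non-compact analogue of the case $\kappa(Y)=0$ of
\cite{KK08}.

\begin{cor}
  A smooth family of canonically polarized varieties over a complete
  K\"ahler manifold of non-negative Ricci curvature is isotrivial. \qed
\end{cor}

For projective bases, Theorem~\ref{thm:main} contains the inequalities
of Kebekus and Kov\'acs.

\begin{cor}
  Assume that $Y$ is projective.
  \begin{enumerate}
  \item If $\Var(f) = \dim Y$, then $K_Y$ is big.
  \item If $\kappa(Y) \geq 0$, then $\Var(f)$ is at most $\kappa(Y)$.
  \item If $K_Y$ is pseudo-effective, or nef, then so is $C \cdot K_Y -
    \lambda$.
  \end{enumerate}
\end{cor}
\begin{proof}
  The second item follows by comparing ranks in Case~(\ref{it:can}). For
  the others, we use twisted K\"ahler--Einstein metrics in the manner of
  Wu and Yau \cite{WY16}. Let $A$ be ample, and let $t_0$ be the infimum
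  of all $t>0$ such that $K_Y+tA$ is big. By Case~(\ref{it:big}), the
  class $C(K_Y+tA)-\lambda$ is pseudo-effective for rational $t>t_0$, and
  hence for $t=t_0$. If $\Var(f)=\dim Y$, then $\lambda$ is big.
  Thus $K_Y+t_0A$ is big, which forces $t_0=0$. If $K_Y$ is
  pseudo-effective, then $t_0=0$ as well. If $K_Y$ is nef, the currents
  are smooth, so that $C(K_Y+tA)-\lambda$ is nef for all $t>0$.
\end{proof}

\begin{rem}
  The proofs of Cases~(\ref{it:complete})--(\ref{it:big}) do not use the
  known results on the Kodaira dimension of the base. The proof of
  Case~(\ref{it:can}) uses one of them: smooth families of canonically
  polarized varieties over projective manifolds of Kodaira dimension zero
  are isotrivial \cite{Taj16}.
\end{rem}

\section{Proof of Theorem~\ref*{thm:main}}
\label{sec:proof}

We may assume that $v \geq 1$. For a K\"ahler metric $\omega$, write
$\Delta = \tr_\omega \ddb$. For a volume form $\sigma$, write $\Ric
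\sigma = -\ddb \log \sigma$, so that $\Ric\omega$ is the Ricci form of
the top power of $\omega$. The letters $B$ and $c$ denote positive
constants that may change from line to line.

\subsection{A differential inequality}
\label{ssec:bochner}

In this subsection, $\omega$ is an arbitrary K\"ahler metric on $Y$, and
$v$ may be any upper bound for $\Var(f)$.

Let $Y^\circ \subset Y$ be the locus where all the numbers $h^q(X_y,
\Lambda^p T_{X_y})$ are minimal. Its complement is a proper analytic
subset. On $Y^\circ$ we have the vector bundles
$$
E_k := R^k f_* \bigl(\Omega^{n-k}_{X/Y} \otimes K_{X/Y}^{-1}\bigr) \cong
R^k f_* \Lambda^k T_{X/Y}.
$$
We identify their elements with harmonic forms, and use the $L^2$-norms
$\|\cdot\|$ defined by $\omega_y$ and $dV_y$. The bundle $E_0$ is
generated by the section $1$, of norm one, and $E_{n+1}=0$. Contraction
with the Kodaira--Spencer class of $w \in T_Y$ gives maps $\theta_w : E_k
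\to E_{k+1}$. They commute with each other and depend holomorphically on
$w$. We need the following estimate for the Chern curvature $\Theta$ of
$E_k$.

\begin{thm}[\cite{Siu86} for $k=1$, \cite{Sch12}; see also
  \cite{BPW22}]\label{thm:curv}
  Let $y \in Y^\circ$, $w \in T_{Y,y}$ and $\nu \in E_{k,y}$. Set $c_w :=
  (1+\Box)^{-1}|\mu_w|^2$, where $\Box$ is the $\bar\partial$-Laplacian
  of $X_y$. Then $c_w \geq 0$, and
  $$
  -\bigl\langle \Theta(w,\bar w)\nu, \nu \bigr\rangle \;\geq\; \int_{X_y}
  c_w |\nu|^2 \, dV_y + \|\theta_w^* \nu\|^2 - \|\theta_w \nu\|^2 .
  $$
\end{thm}

The cited papers give an exact formula with three terms. The first is
the integral above. The other two involve the contractions of $\nu$ with
$\bar\mu_w$ and $\mu_w$. We have kept only their harmonic parts, since
the remaining parts contribute non-negatively.

Define holomorphic maps and their squared operator norms by
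$$
\tau_k : T_{Y^\circ}^{\otimes k} \to E_k, \quad w_1 \otimes \dots
\otimes w_k \mapsto \theta_{w_1} \cdots \theta_{w_k} 1, \qquad M_k :=
\|\tau_k\|_{\mathrm{op}}^2 .
$$
Then $M_0=1$, $M_{n+1}=0$, and $M_1$ is the largest eigenvalue of $\WP$
with respect to $\omega$. The $M_k$ are continuous on $Y^\circ$. They are
locally bounded on $Y$, because $\mu_w$ depends smoothly on $w \in T_Y$
over all of $Y$ \cite{Sch12}, and harmonic projection does not increase
norms.

Set $\epsilon_1 := 2$ and $\epsilon_k := 1$ for $k>1$. Define numbers
$R_k$ by $R_{n+1} := 0$ and
\begin{equation}\label{eq:rec}
  \epsilon_k R_k = k + \frac{v+k}{k+1}\, R_{k+1}, \qquad 1 \leq k \leq n.
\end{equation}
Solving the recursion gives
$$
2R_1 = \sum_{k=1}^n \frac kv \binom{v+k-1}{k} = \sum_{k=1}^n
\binom{v+k-1}{k-1} = \binom{n+v}{n-1},
$$
so that $R_1=C$. Put $S_k := R_1 \cdots R_k$ and $S_0 := 1$. The function
that we will estimate is
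$$
\Phi := \max_{1 \leq k \leq n} \, (M_k/S_k)^{1/k}.
$$
By construction,
\begin{equation}\label{eq:WP}
  \WP \leq C \, \Phi \, \omega \qquad \text{on } Y^\circ.
\end{equation}
In the next lemma, the Ricci endomorphism of $T_Y$ acts on $T_Y^{\otimes
  k}$ as a derivation.

\begin{lem}\label{lem:support}
  Let $y \in Y^\circ$ be a point with $\Phi(y)>0$. Then there are a
  number $k$ and a local holomorphic section $\xi$ of $T_Y^{\otimes k}$
  with $|\xi(y)|=1$ such that the smooth function
  $$
  \psi := \frac1k \log \frac{\|\tau_k \xi\|^2}{S_k |\xi|^2} \;\leq\; \log
  \Phi
  $$
  satisfies $\psi = \log \Phi$ and $\Delta \psi \geq \Phi + \frac1k
  \langle \Ric \xi, \xi \rangle$ at the point $y$.
\end{lem}
\begin{proof}
  Choose $k$ such that $M_k = S_k\Phi^k$ at $y$, and a unit vector $\xi$
  at $y$ with $\|\tau_k\xi\|^2 = M_k$. Extend $\xi$ to a holomorphic
  section with $\nabla \xi (y) = 0$, and set $\nu := \tau_k \xi$. All
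  computations below take place at $y$. Let $W \subset T_{Y,y}$ be the
  orthogonal complement of $\ker \tau_1$, so that $\dim W \leq v$. The
  map $\tau_k$ factors through the orthogonal projection onto $\Sym^k W$.
  Hence $\xi \in \Sym^k W$. Complete an orthonormal basis of $W$ to an
  orthonormal basis $(e_j)$ of $T_{Y,y}$, with $e_1 = \xi$ if $k=1$.
  Write $\theta_j := \theta_{e_j}$ and $\xi = \sum e_j \otimes \xi_j$,
  where $\sum |\xi_j|^2 = 1$.

  The trace of the curvature of $T_Y$ is the Ricci endomorphism. Since
  $\xi$ and $\nu$ are holomorphic and $\nabla\xi = 0$, we get
  \begin{equation}\label{eq:bochner}
    k\,\Delta\psi \geq \langle \Ric \xi, \xi \rangle - \frac{1}{M_k}
    \sum\nolimits_j \bigl\langle \Theta(e_j, \bar e_j) \nu, \nu
    \bigr\rangle .
  \end{equation}
  We estimate the three terms given by Theorem~\ref{thm:curv}. First,
  the Cauchy--Schwarz inequality yields
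  $$
  M_k = \sum\nolimits_j \langle \tau_{k-1}\xi_j, \theta_j^* \nu \rangle
  \leq M_{k-1}^{1/2} \Bigl( \sum\nolimits_j \|\theta_j^*\nu\|^2
  \Bigr)^{1/2},
  $$
  that is, $\sum \|\theta_j^*\nu\|^2 \geq M_k^2/M_{k-1}$.

  Second, $\theta_j \nu = \tau_{k+1}(e_j \otimes \xi)$ vanishes unless
  $e_j \in W$, and depends only on the symmetrization of $e_j \otimes
  \xi$. As $\xi$ is symmetric, this symmetrization has squared norm
  $(1+k|\xi_j|^2)/(k+1)$. Summing over the $e_j \in W$, we find
  $$
  \sum\nolimits_j \|\theta_j \nu\|^2 \leq \frac{v+k}{k+1} \, M_{k+1}.
  $$

  Third, the integrals are non-negative. If $k=1$, then $\nu =
  \mu_{e_1}$. Since $(1+\Box)^{-1}$ is a positive self-adjoint operator
  that fixes the constants, we then have
  $$
  \int_{X_y} c_{e_1} |\nu|^2 \, dV_y \geq \Bigl( \int_{X_y}
  |\mu_{e_1}|^2 \, dV_y \Bigr)^2 = M_1^2 .
  $$

  Substituting into \eqref{eq:bochner} gives
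  $$
  k\,\Delta\psi \geq \langle \Ric \xi, \xi \rangle + \epsilon_k
  \frac{M_k}{M_{k-1}} - \frac{v+k}{k+1} \cdot \frac{M_{k+1}}{M_k}.
  $$
  By the choice of $k$, we have $M_k/M_{k-1} \geq R_k \Phi$ and
  $M_{k+1}/M_k \leq R_{k+1}\Phi$. The lemma now follows from
  \eqref{eq:rec}.
\end{proof}

\begin{prop}\label{prop:ineq}
  Assume that $\Ric \omega \geq -(1+b)\,\omega$ for a continuous function
  $b \geq 0$. Then the locally bounded function $u := \log \max(\Phi, 1)$
  satisfies
  $$
  \Delta u \geq e^u - 1 - b
  $$
  on $Y$, in the sense of distributions.
\end{prop}
\begin{proof}
  At each point $y \in Y^\circ$, the function $u$ is touched from below
  by a smooth function whose Laplacian at $y$ is at least
  $(e^u-1-b)(y)$. Indeed, we may take $\psi$ from Lemma~\ref{lem:support}
  if $\Phi(y)>1$, and the constant $0$ otherwise. Since $u$ and $b$ are
  continuous on $Y^\circ$, this inequality in the barrier sense implies
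  the one in the sense of distributions there.

  Near a point of $Y \setminus Y^\circ$, with coordinates $z$, the
  function $u+B|z|^2$ is bounded, and for large $B$ it is subharmonic
  outside of a proper analytic subset. It therefore extends as a
  subharmonic function. Thus $\Delta u$ is a measure whose restriction to
  the null set $Y \setminus Y^\circ$ is non-negative.
\end{proof}

\subsection{The case where $\boldsymbol{\omega}$ is complete}

Proposition~\ref{prop:ineq} applies with $b=0$ and gives $\Delta u \geq
u^2/2$. By \eqref{eq:WP} and the continuity of $\WP$, it suffices to show
that $u=0$ almost everywhere.

Being subharmonic and locally bounded, $u$ lies in
$W^{1,2}_{\mathrm{loc}}$. Let $Y_r$ be the ball of radius $r$ about a
fixed point. Let $0 \leq \zeta \leq 1$ be a Lipschitz function with
$\zeta=1$ on $Y_r$, $\zeta = 0$ outside of $Y_{2r}$, and $|\nabla \zeta|
\leq 1/r$. Testing against $u^{p-2}\zeta^{2p}$ with $p \geq 3$, we obtain
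\begin{align*}
  c \int u^p \zeta^{2p} &\leq -(p-2) \int u^{p-3} \zeta^{2p} |\nabla u|^2
  + 2p \int u^{p-2} \zeta^{2p-1} |\nabla u| \, |\nabla \zeta| \\
  &\leq \frac{p^2}{(p-2)\,r^2} \int (u\zeta^2)^{p-1}.
\end{align*}
H\"older's inequality then gives
$$
\|u\|_{L^p(Y_r)} \leq \|u\zeta^2\|_{L^p} \leq B\,p\,r^{-2}
\vol(Y_{2r})^{1/p},
$$
with $B$ independent of $p$ and $r$. By Bishop's theorem, $\vol(Y_{2r})$
grows at most exponentially in $r$. For $p=r$, the right hand side is
therefore $O(1/r)$. Letting $r \to \infty$ shows that $u=0$. This proves
Case~(\ref{it:complete}).

\subsection{The case of the K\"ahler--Ricci flow}

Define $\Phi(y,t)$ using the metric $\omega(t)$. This function is bounded
on $Y^\circ \times [0,T]$, and we have to show that $t\,\Phi \leq 1$.
Choose a smooth function $\rho \leq 0$ on $Y^\circ$ that tends to
$-\infty$ along $Y \setminus Y^\circ$ and satisfies $\ddb \rho \geq
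-\omega(0)$. For $\delta>0$, the function $t\,\Phi\, e^{\delta\rho}$
attains a positive maximum at a point $(y,s) \in Y^\circ \times (0,T]$.

Apply Lemma~\ref{lem:support} to $\omega(s)$ at $y$, and let $\psi$
depend on $t$ through the norm of $\xi$. The flow equation gives
$\partial_t \psi = \frac1k \langle \Ric \xi, \xi\rangle$ at $(y,s)$, and
hence $(\Delta-\partial_t)\psi \geq \Phi$. The function $\log t + \psi +
\delta\rho$ has a local maximum at $(y,s)$, so that
$$
0 \geq (\Delta - \partial_t)(\log t + \psi + \delta \rho) \geq \Phi(y,s)
- 1/s - B\delta,
$$
with $B$ independent of $\delta$. It follows that $t\,\Phi\,
e^{\delta\rho} \leq 1+BT\delta$ everywhere. Letting $\delta \to 0$ proves
Case~(\ref{it:flow}).

\subsection{An estimate for singular metrics}

The two remaining cases will follow from a single statement about
degenerate Monge--Amp\`ere equations. We use three facts. Let $Z$ be a
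projective manifold of dimension $d \geq 1$, let $\chi$ be a smooth
closed semipositive form with $\int \chi^d > 0$, and let $\sigma \neq 0$
be a positive measure with density in $L^p$ for some $p>1$. Then
\begin{equation}\label{eq:MA}
  (\chi + \ddb \varphi)^d = e^\varphi \sigma
\end{equation}
has a unique bounded $\chi$-plurisubharmonic solution \cite{EGZ09}. The
solution dominates every bounded subsolution \cite[Sect.~6]{BEGZ10}. It
depends continuously, in the uniform norm, on the density in $L^p$
\cite{GLZ18}.

\begin{setup}\label{setup}
  With $Z$, $\chi$ and $\sigma$ as above, let $D = \sum D_i$ be a simple
  normal crossing divisor on $Z$ and let $m_i \geq 1$ be integers. We
  view $Z$ as an orbifold whose charts are branched to order $m_i$ along
  $D_i$. Fix an orbifold volume form $dV$, and sections $s_i$ defining
  the $D_i$, with smooth norms $|s_i| \leq 1$. We assume the following.
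  \begin{enumerate}
  \item[(a)] Outside of an algebraic set $\Sigma \subset D$ of
    codimension at least two in $Z$, the orbifold is covered by charts
    that carry families obtained from $f$ by holomorphic base change.
    Over each point of $Z \setminus D$, the fibers of these families are
    isomorphic to each other.
  \item[(b)] On $Z \setminus D$, the measure $\sigma$ is a smooth volume
    form with $\Ric \sigma \geq -\chi$.
  \item[(c)] There are numbers $a_i \geq 0$ with $\sum a_i \int_{D_i}
    \chi^{d-1} = 0$ such that $\sigma \geq c\,|s_i|^{2a_i} dV$ locally
    near each point of a dense Zariski-open subset of $D_i$.
  \end{enumerate}
\end{setup}

The scheme of isomorphisms between fibers of $f$ is finite over $Y \times
Y$. Two of the families in (a) are therefore locally isomorphic outside
of a proper analytic subset of their common domain. In particular, $\WP$
is well defined on $Z \setminus D$. Likewise, for any orbifold K\"ahler
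metric, the function $u$ of Proposition~\ref{prop:ineq} is well defined
almost everywhere on $Z$.

\begin{prop}\label{prop:sing}
  In Setup~\ref{setup}, the solution of \eqref{eq:MA} satisfies $\WP \leq
  C(\chi + \ddb\varphi)$ on $Z \setminus D$.
\end{prop}

Following an idea of Guenancia \cite{Gue16, Gue22}, we approximate the
solution by metrics that violate the Ricci bound only slightly in $L^1$.

\begin{claim}\label{claim:L1}
  Let $\omega$ be an orbifold K\"ahler metric with $\Ric \omega \geq
  -\omega - \beta$, where $\beta$ is a continuous semipositive orbifold
  form. Then $\int_Z (e^u-1)\,\omega^d \leq \int_Z (\tr_\omega \beta) \,
  \omega^d$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:L1}]
  Choose smooth functions $0 \leq \zeta_r \leq 1$ that vanish near
  $\Sigma$, equal $1$ outside of its $r$-neighborhood, and satisfy
  $|\nabla\zeta_r|^2 + |\Delta \zeta_r| \leq B r^{-2}$. This neighborhood
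  has volume $O(r^4)$. The integrals $I_r := \int (e^u-1)\zeta_r^3$ are
  finite. Proposition~\ref{prop:ineq}, H\"older's inequality and the bound
  $u^3 \leq 6(e^u-1)$ give
  $$
  I_r \leq \int \tr_\omega\beta + \int u \, \Delta (\zeta_r^3) \leq \int
  \tr_\omega\beta + B \, r^{-2} \, r^{8/3} \, I_r^{1/3}.
  $$
  Hence $I_r$ stays bounded as $r \to 0$, the last term tends to zero,
  and Fatou's lemma applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sing}]
  Fix an orbifold K\"ahler metric $\omega_0$ that differs from a K\"ahler
  form $\omega_Z$ on the manifold $Z$ by $\ddb$ of a continuous function.
  Let $\eta_i$ be the curvature form of the norm $|s_i|$, and set
  $$
  g := \sum a_i \log |s_i|^2 - \log \frac{\sigma}{dV}, \qquad \eta :=
  \chi + \Ric dV + \sum a_i \eta_i .
  $$
  By (b), we have $\eta + \ddb g = \chi + \Ric\sigma \geq 0$ on $Z
  \setminus D$. By (c), the function $g$ is locally bounded from above
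  outside of a set of codimension two. It therefore extends to an
  $\eta$-plurisubharmonic function on the orbifold, and is bounded from
  above.

  We first regularize $\sigma$. Let $G$ be a smooth convex function with
  $G(x)=0$ for $x \leq -1$ and $G(x)=x$ for $x \geq 1$. With $\ell :=
  \sum \log|s_i|^2$ and $\delta>0$, put
  $$
  g_\delta := G(g + \delta \ell + 1/\delta) - 1/\delta, \qquad
  \sigma_\delta := e^{-g_\delta} \prod (|s_i|^2+\delta')^{a_i} \, dV .
  $$
  The function $g_\delta$ is constant near $D$, so $\sigma_\delta$ is an
  orbifold volume form. We choose $0<\delta' \leq \delta$ so small that
  replacing $\delta'$ by $0$ changes $\sigma_\delta/dV$ by at most
  $\delta$. Since $g_\delta \geq g+\delta\ell$, we then have
  $\sigma_\delta \leq e^{-\delta\ell}\sigma + \delta\, dV$. By H\"older's
  inequality and dominated convergence, the densities of $\sigma_\delta$
  on the manifold $Z$ converge to that of $\sigma$ in $L^q$, for some
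  $q>1$.

  The forms $\eta_{i,\delta} := \eta_i + \ddb \log (|s_i|^2+\delta')$
  satisfy $\eta_{i,\delta} \geq \frac{\delta'}{|s_i|^2+\delta'}\,\eta_i$.
  Convexity of $G$ gives
  $$
  \eta + \ddb g_\delta \geq (1-G')\,\eta - \delta\, G' \sum \eta_i,
  $$
  where $0 \leq G' \leq 1$ is evaluated at $g+\delta\ell+1/\delta$. Hence
  there are uniformly bounded continuous functions $b_\delta \geq 0$,
  tending to zero locally uniformly on $Z \setminus D$, such that
  $$
  \eta + \ddb g_\delta \geq -b_\delta\,\omega_0 \qquad \text{and} \qquad
  \beta_\delta := \sum a_i \eta_{i,\delta} + b_\delta\,\omega_0 \geq 0 .
  $$

  For $t>0$, the Aubin--Yau theorem provides orbifold K\"ahler metrics
  $$
  \omega_{t,\delta} = \chi + t\omega_0 + \ddb \varphi_{t,\delta} \qquad
  \text{with} \qquad \omega_{t,\delta}^d = e^{\varphi_{t,\delta}}
  \sigma_\delta .
  $$
  Their Ricci forms are
  $$
  \Ric \omega_{t,\delta} = -\omega_{t,\delta} + t\omega_0 + (\eta + \ddb
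  g_\delta) - \sum a_i \eta_{i,\delta} \;\geq\; -\omega_{t,\delta} -
  \beta_\delta .
  $$
  We apply the three facts above to the forms $\chi+t\omega_Z$. As
  $\delta \to 0$, the functions $\varphi_{t,\delta}$ converge uniformly
  to the bounded solution $\varphi_t$ of the same equation with $\sigma$
  in place of $\sigma_\delta$. Both $\varphi$ and the $\varphi_{t'}$ with
  $t'<t$ are subsolutions of that equation. Thus $\varphi_t$ decreases to
  a bounded function as $t \to 0$. By the Bedford--Taylor continuity
  theorem and uniqueness, this function is $\varphi$.

  For fixed $t$, the measures $\omega_0 \wedge \omega_{t,\delta}^{d-1}$
  converge weakly to a product of currents with bounded potentials, which
  has no mass on $D$. Consequently $\int b_\delta\, \omega_0 \wedge
  \omega_{t,\delta}^{d-1} \to 0$, and (c) gives
  $$
  \lim_{\delta \to 0} \int_Z \beta_\delta \wedge \omega_{t,\delta}^{d-1}
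  = 2\pi \sum a_i \int_{D_i} (\chi + t\omega_Z)^{d-1} = O(t).
  $$
  We can therefore choose $(t_j, \delta_j) \to (0,0)$ such that the
  integrals on the left tend to zero and $|\varphi_{t_j,\delta_j} -
  \varphi_{t_j}| \leq 1/j$. Let $\omega_j$ be the corresponding metrics
  and $u_j$ the associated functions. By Claim~\ref{claim:L1}, we have
  $\int (e^{u_j}-1)\,\omega_j^d \to 0$. The volume forms $\omega_j^d$ are
  uniformly bounded from below on compact subsets of $Z \setminus D$, so
  $u_j \to 0$ in $L^1_{\mathrm{loc}}(Z \setminus D)$. Finally,
  \eqref{eq:WP} gives $e^{-u_j}\WP \leq C\omega_j$, and $\omega_j$
  converges weakly to $\chi+\ddb\varphi$. The proposition follows.
\end{proof}

The form $\WP$ on $Y$ is smooth and compatible with base change, and the
currents of Definition~\ref{def:currents} are positive. It is thus enough
to prove Cases~(\ref{it:big}) and (\ref{it:can}) over a dense
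Zariski-open set, and we are free to blow up $Y$ and pull back $f$.

\subsection{The case where $\boldsymbol{K_Y+A}$ is big}
\label{ssec:big}

The divisor $A$ is $\Q$-linearly equivalent to a klt boundary, so $K_Y+A$
has a canonical model \cite{BCHM10}. Replace $Y$ by a common resolution,
and $A$ and $\alpha$ by their pull-backs. Then $K_Y + A \sim_\Q P + \sum
a_i D_i$. Here $P$ is the pull-back of an ample divisor on the canonical
model, the $a_i$ are non-negative, and $D = \sum D_i$ has simple normal
crossings and is exceptional over the canonical model. In particular,
$P^{\dim Y-1} \cdot D_i = 0$.

Let $r$ be sufficiently divisible, and let $(\gamma_j)$ be a basis of
$H^0(Y, r(K_Y+A))$. Let $r\chi$ be the pull-back of the Fubini--Study
form under the associated morphism, so that $\chi \in 2\pi c_1(P)$. Using
a metric on $A$ with curvature $\alpha$, define the measure $\sigma :=
(\sum |\gamma_j|^2)^{1/r}$. It is the product of $\prod |s_i|^{2a_i}$ and
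a smooth volume form, and $\Ric \sigma = -\chi+\alpha$ outside of $D$.
The twisted K\"ahler--Einstein current is $\chi + \ddb\varphi$, where
$\varphi$ solves \eqref{eq:MA}. Setup~\ref{setup} holds with $Z=Y$ and
all $m_i=1$. Proposition~\ref{prop:sing} thus proves
Case~(\ref{it:big}).

\subsection{The case where $\boldsymbol{\kappa(Y) \geq 0}$}
\label{ssec:can}

By \cite{Taj16}, the family is isotrivial on the very general fibers of
the Iitaka fibration. This settles the case $\kappa(Y)=0$, so assume that
$d := \kappa(Y) \geq 1$. The canonical ring is finitely generated
\cite{BCHM10}. Resolve the base locus of $|rK_Y|$ for sufficiently
divisible $r$, flatten the resulting morphism, and resolve base and total
space. We may then assume that the Iitaka fibration is a morphism $h: Y
\to Z$ of projective manifolds with the following properties.
\begin{itemize}
\item We have $K_Y \sim_\Q h^*P+N$, where $P$ is semiample and big, $N$
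  is effective, and $h^0(Y,mK_Y) = h^0(Z,mP)$ for all sufficiently
  divisible $m$.
\item The pair $(Y, \Supp N)$ is log smooth over the complement of a
  simple normal crossing divisor $D = \sum D_i \subset Z$.
\item Every divisor whose image under $h$ has codimension at least two is
  exceptional over the original manifold.
\end{itemize}
Let $(\gamma_j)$ be a basis of $H^0(Y, rK_Y)$, and let $r\chi$ be the
associated Fubini--Study form on $Z$. Set
$$
\Psi := \Bigl(\sum |\gamma_j|^2\Bigr)^{1/r} \qquad \text{and} \qquad
\sigma := h_*\Psi .
$$
The measure $\sigma$ has density in $L^p$ for some $p>1$, and the
canonical current is $h^*(\chi+\ddb\varphi)$, where $\varphi$ solves
\eqref{eq:MA}; see \cite{ST12}. It remains to verify Setup~\ref{setup}.

On $Z \setminus D$, the measure $\sigma$ is a smooth volume form. There,
$r(\chi + \Ric \sigma)$ is the curvature of the line bundle $h_*
\mathcal{O}_Y(rK_{Y/Z})$ with its fiberwise $L^{2/r}$-norm. This
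curvature is semipositive \cite{BP08}, which gives (b).

For each $i$, choose a component $Q_i$ of $h^{-1}(D_i)$ that dominates
$D_i$. If possible, choose one that is not contained in $\Supp N$. Let
$m_i$ be its multiplicity in $h^*D_i$, and let $m_i a_i$ be its
coefficient in $N$. Near a general point of $Q_i$ there are coordinates
in which
$$
h(x) = (x_1^{m_i}, x_2, \dots, x_d),
$$
and the density of $\Psi$ is at least $c\,|x_1|^{2m_ia_i}$. Integrating
along the fibers gives the lower bound in (c). The same coordinates show
that the orbifold charts at general points of $D_i$ lift to $Y$. Over $Z
\setminus D$, we use local sections of $h$. The moduli map of $f$ is
constant on very general fibers of $h$, hence on all fibers over $Z
\setminus D$. Pulling back $f$ under these lifts thus gives (a).

For the vanishing in (c), assume that $a_i>0$. Then $\Supp N$ contains
every component of $h^{-1}(D_i)$ that dominates $D_i$. For small rational
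$t>0$, we therefore have $t\,h^*D_i \leq N+N'$, where $N'$ is effective
and exceptional over the original manifold. For sufficiently divisible
$m$, it follows that
$$
h^0\bigl(Z, m(P+tD_i)\bigr) \leq h^0\bigl(Y, m(K_Y+N')\bigr) = h^0(Z,
mP).
$$
Hence $\vol(P+tD_i)$ is constant for small $t \geq 0$. Its derivative at
$t=0$ is $d\,P^{d-1} \cdot D_i$ by \cite[Thm.~A]{BFJ09}, and so
$\int_{D_i} \chi^{d-1}=0$.

Proposition~\ref{prop:sing} now applies. By the observation following
Setup~\ref{setup}, the Weil--Petersson form of $f$ agrees over $Z
\setminus D$ with the pull-back of the one on $Z \setminus D$. This
proves Case~(\ref{it:can}), and with it Theorem~\ref{thm:main}. \qed

\section{Families over Stein manifolds}

A projective manifold is of general type exactly if it carries a possibly
singular K\"ahler--Einstein metric of negative curvature. In this form,
the statement that bases of maximal variation are of general type extends
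to Stein manifolds.

\begin{thm}\label{thm:stein}
  Let $f: X \to Y$ be a smooth family of canonically polarized varieties
  over a Stein manifold, with $\Var(f)=\dim Y$. Then $Y$ carries a closed
  positive $(1,1)$-current $\omega$ with $\WP \leq C\omega$. On the open
  set where the Kodaira--Spencer map is injective, $\omega$ is a smooth
  K\"ahler metric with $\Ric\omega=-\omega$.
\end{thm}
\begin{proof}
  Exhaust $Y$ by relatively compact, strictly pseudoconvex domains with
  smooth boundary. They carry complete K\"ahler metrics $\omega_j$ with
  $\Ric \omega_j = -\omega_j$ \cite{CY80}. By the Schwarz lemma for
  volume forms \cite{Yau78}, the local potentials $\log\det\omega_j$
  decrease with $j$. Theorem~\ref{thm:main} gives $\WP \leq C\omega_j$,
  so their limit is not identically $-\infty$. The $\omega_j$ therefore
  converge to a closed positive current $\omega$ with $\WP \leq C\omega$.

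  On a compact set where $\WP$ is positive, the $\omega_j$ are bounded
  from below and their determinants are bounded from above. They are thus
  uniformly equivalent to a fixed metric. The Evans--Krylov and Schauder
  estimates then give smooth convergence.
\end{proof}

\end{document}
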